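# Vanishing central values and Selmer groups of symplectic motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be the $p$-adic Galois representation attached to a regular algebraic cuspidal representation $\Pi$ of $\mathrm{GL}_{2m}/\mathbb Q$ of symplectic type. We prove that $L(\frac12,\Pi)=0$ implies $H^1_f(\mathbb Q,V)\neq0$ at every prime $p$ of finite slope, under one mild condition that is empty for $m\equiv0,1\pmod 4$. There is no hypothesis on the root number, on the residual representation, or of ordinarity. The theorem applies to odd symmetric powers of elliptic curves and modular forms. We also prove a version over totally real fields satisfying Leopoldt's conjecture. It gives a rank-zero $p$-converse theorem for elliptic curves over real abelian fields that includes supersingular primes, Eisenstein primes and $p=2$.

## 1. Introduction

### 1.1 Results

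Let $F$ be a totally real field of degree $d$, let $p$ be any prime, and fix $\overline{\mathbb Q}_p\cong\mathbb C$. Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_{2m}(\mathbb A_F)$ of symplectic type. Write $\phi_v$ for its local parameters and $\varepsilon(\Pi)$ for its root number. At a real place $\tau$,
$$\phi_\tau=\bigoplus_{i=1}^m\mathrm{Ind}_{\mathbb C^\times}^{W_{\mathbb R}}(z/\bar z)^{\lambda_{\tau,i}},\qquad \lambda_{\tau,1}>\dots>\lambda_{\tau,m}>0,\quad\lambda_{\tau,i}\in\tfrac12+\mathbb Z .$$
Let $V\cong V^*(1)$ be the associated $p$-adic representation of $G_F$. The Bloch–Kato conjecture predicts that $\dim H^1_f(F,V)=\operatorname{ord}_{s=1/2}L(s,\Pi)$. In particular it predicts
$$L(\tfrac12,\Pi)=0\ \Longrightarrow\ H^1_f(F,V)\ne0. \tag{$*$}$$
For an elliptic curve, $(*)$ is the rank-zero converse to the theorem of Gross–Zagier and Kolyvagin.

Call a finite place $v$ *relevant* if $\phi_v$, as a representation of $W_{F_v}\times\mathrm{SL}_2$, contains an irreducible symplectic representation with odd multiplicity. For example, $v$ is relevant if $\Pi_v$ is a discrete series representation.

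**Theorem A.** *Let $F=\mathbb Q$. Assume:*

- *(A1) (finite slope) the Weil group acts on $\phi_p$ through a sum of characters; this holds if $V$ is semistable at $p$;*
- *(A2) either $m\equiv0,1\pmod4$, or $\lambda_1-\lambda_2\ge2$, or some prime other than $p$ is relevant.*

*Then $(*)$ holds.*

We normalize the cyclotomic character to have Hodge–Tate weight $+1$.

**Theorem B.** *Assume:*

- *(B1) Leopoldt's conjecture holds for $(F,p)$; this is known if $F/\mathbb Q$ is abelian [Br];*
- *(B2) for each $\mathfrak p\mid p$ we have $\phi_{\mathfrak p}=\bigoplus_{i=1}^m(\alpha_i\oplus\alpha_i^{-1})$, for characters with $\alpha_i\alpha_j\ne1$ for all $i,j$, and the saturated $(\varphi,\Gamma)$-submodule of $D_{\rm rig}(V|_{G_{F_{\mathfrak p}}})$ corresponding to $\bigoplus\alpha_i$ has only positive Hodge–Tate weights;*
- *(B3) either $\varepsilon(\Pi)=(-1)^{dm(m-1)/2}$, or some finite place is relevant.*

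*Then $(*)$ holds.*

Condition (B2) is a non-criticality condition. It does not require $V$ to be ordinary.

**Corollary C.** *Let $f\in S_k(\Gamma_0(N))$ be a non-CM newform, and let $V_f\cong V_f^*(1)$ be its self-dual $p$-adic representation. Let $n$ be odd. Suppose that $f$ is not supercuspidal at $p$, for example that $p^2\nmid N$. If $k=2$ and $n\equiv3,5\pmod 8$, suppose also that some prime other than $p$ divides $N$ exactly once. If $L(\mathrm{Sym}^nf,s)$ vanishes at its centre, then*
$$H^1_f\big(\mathbb Q,(\mathrm{Sym}^nV_f)(\tfrac{1-n}2)\big)\neq0 .$$

**Corollary D.** *Let $F$ be a real abelian field and $E/F$ a modular elliptic curve. Suppose that at each $\mathfrak p\mid p$ the curve has good reduction, and that either the reduction is ordinary or $[F_{\mathfrak p}:\mathbb Q_p]$ is odd. Let $E'$ be $E$ or any quadratic twist of $E$. If $\mathrm{Sel}_{p^\infty}(E'/F)$ is finite, then $L(E'/F,1)\ne0$.*

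Elliptic curves over real quadratic and totally real cubic fields are modular [FLS, DNS]. So over a cyclic cubic field, Corollary D applies to every elliptic curve and every $p$ prime to its conductor.

### 1.2 Previous results

*Dimension two.* Converse theorems have mostly come from Iwasawa main conjectures. Examples are [SU3] at ordinary primes, the paper of Castella and Wan [CW] at supersingular primes, [FW, CLW] for non-ordinary newforms, and [W1] for ordinary Hilbert modular forms. These results need hypotheses on the residual representation. Deformations in characteristic zero were used in [SU1, Ur, MTW]. For elliptic curves over $\mathbb Q$, OpenAI [OA] has announced the converse in coranks zero and one at every prime; see also Burungale and Tian [BT1, BT2]. We do not use any of these results.

*Higher dimension.* For conjugate self-dual representations over an imaginary quadratic field, Bellaïche and Chenevier [BC] treated root number $-1$, and Skinner and Urban [SU2] announced $(*)$ for both signs. Both works take $p$ split and of good reduction. Both exclude the Hodge–Tate weights $0$ and $1$, and hence all symmetric powers of elliptic curves. Wan [W2] treats ordinary, residually irreducible representations over CM fields. A result over a CM field does not separate $V$ from its quadratic twist, so it does not give $(*)$ over $F$. Over $\mathbb Q$, Mundy [Mu1] treated the symmetric cube with odd order of vanishing, conditionally on conjectures about $G_2$. He has also announced work on odd order of vanishing for more general symplectic representations.

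*What is new.* We prove $(*)$ over $\mathbb Q$ itself, in every even dimension, for both root numbers, and with the weights $0$ and $1$ allowed. To my knowledge, for $m\geq2$ the case of even order of vanishing over $\mathbb Q$ was open, apart from representations induced from CM fields. For $m=1$ the two theorems remove all hypotheses on the residual representation and on the size of $p$, at the primes to which they apply.

### 1.3 Method

Consider the automorphic representations of $\mathrm{SO}(2m+1,2)$ with parameter $\Pi\boxplus|\cdot|^{1/2}\boxplus|\cdot|^{-1/2}$. For $m=1$ these are the Saito–Kurokawa representations studied by Piatetski-Shapiro and Waldspurger. When $\varepsilon(\Pi)=+1$ and $L(\frac12,\Pi)=0$, the member $\Theta$ whose local components are all Langlands quotients is cuspidal.

This $\Theta$ is not holomorphic. If $\lambda_m=\frac12$ it has no Betti cohomology either. Our main observation is that it still has coherent cohomology, and that cuspidality makes this class *interior*. By the vanishing theorems of Boxer and Pilloni [BP], interior classes of finite slope deform in families that are generically tempered.

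Ribet's lattice construction then gives a non-split extension. Following Kisin, [SU1] and [BC], we control it at $p$ by interpolating crystalline periods. We control it at the bad places by interpolating one more Hecke operator at each of them. Related questions about monodromy are studied in [Mu2]. Theta lifts whose constant term is governed by a central value also appear, on unitary groups, in [OA].

We produce one Selmer class, and we prove nothing about the converse in rank one. The proofs use [BP] and the endoscopic classification for odd orthogonal groups [Ar, AGIKMS, Is]. The last outstanding input to that classification, the twisted weighted fundamental lemma, is supplied by the recent preprint [HD].

## 2. Conventions and standard facts

### 2.1 Galois representations

Uniformizers correspond to geometric Frobenius elements. We write $\mathrm{cyc}$ for the cyclotomic character. Coefficients lie in a finite extension $L/\mathbb Q_p$, which we enlarge freely. We also regard each $\phi_v$ as a Weil–Deligne representation.

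By [BGGT, Thm. 2.1.1] and [Ca], each $\Pi_v$ is tempered. The semisimple representation $V$ is de Rham with $\tau$-weights $\frac12\pm\lambda_{\tau,i}$, and
$$\mathrm{WD}(V|_{G_{F_v}})^{F\text{-ss}}\cong\phi_v\otimes|\cdot|^{1/2}$$
at every finite place. Thus $V$ is pure of weight $-1$, and none of its constituents is $1$ or $\mathrm{cyc}$. The Frobenius eigenvalues on the kernel of the monodromy operator $N$ have absolute value at most $q_v^{-1/2}$. Since $V\cong V^*(1)$, it follows that for $v\nmid p$ and $\mathfrak p\mid p$,
$$H^1(F_v,V)=0,\qquad D_{\rm cris}(V|_{G_{F_{\mathfrak p}}})^{\varphi=1}=0,\qquad H^1_f(F_{\mathfrak p},V)=H^1_g(F_{\mathfrak p},V).\tag{2.1}$$

### 2.2 Odd orthogonal groups

Let $\pi$ be an irreducible representation of an odd special orthogonal group over a non-archimedean field. Let $P$ be the stabilizer of an isotropic line. A character $\chi$ is an *exponent* of $\pi$ if the factor $\mathrm{GL}_1$ of the Levi subgroup acts by $\chi$ on a subquotient of the normalized Jacquet module $r_P(\pi)$. For a split group of rank $r$, a *refinement* of $\pi$ is a tuple $(\chi_1,\dots,\chi_r)$ with $\pi\hookrightarrow\chi_1\times\dots\times\chi_r\rtimes1$.

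**Lemma 2.1.** *Let $\pi$ be tempered, with parameter $\phi$.*

1. *Every exponent of $\pi$ occurs in $\ker N\subset\phi$.*
2. *If $(\chi_i)$ is a refinement of $\pi$, the Weil group acts on $\phi$ by $\bigoplus(\chi_i\oplus\chi_i^{-1})$. Conversely, if the group is split, $\pi$ is generic, and the Weil group acts by characters, then $\pi$ has a refinement.*

*Proof.* (1) Embed $\pi$ in $\pi_1\times\dots\times\pi_k\rtimes\pi_0$, with all $\pi_i$ in the discrete series. Then $\phi=\phi_{\pi_0}\oplus\bigoplus_{i\ge1}(\phi_{\pi_i}\oplus\phi_{\pi_i}^\vee)$. By the geometric lemma, an exponent $\chi$ of $\pi$ is either the first character in a Jacquet module of some $\pi_i$ or $\pi_i^\vee$, or an exponent of $\pi_0$.

In both cases $\chi=\chi_0|\cdot|^{(a-1)/2}$ for a summand $\chi_0\boxtimes S_a$ of $\phi$, where $S_a$ is the irreducible $a$-dimensional representation of $\mathrm{SL}_2$. For $i\geq1$ this is the formula for the Jacquet module of a Steinberg representation. For $\pi_0$ it is [MT, Lemma 3.6], together with the identification of Jordan blocks with the parameter [Mœ]. This character is $\ker N$ on that summand.

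(2) The first statement is the compatibility of parameters with cuspidal support [Mœ]. For the converse, the parameter of a generic supercuspidal representation of $\mathrm{SO}_{2a+1}$ is a sum of irreducible symplectic representations of the Weil group [JS]. So the cuspidal support of $\pi$ must lie on the torus. ∎

We also use the following consequence of [Ar, Is].

**(2.2)** Let $\pi$ lie in the discrete spectrum of an odd special orthogonal group over $F$. Suppose that its infinitesimal character at each real place is $(k_1,\dots,k_r)\in(\frac12+\mathbb Z)^r$, with $k_j-k_{j+1}\ge2$ and $k_r\ge\frac32$. Then its Arthur parameter is trivial on Arthur's $\mathrm{SL}_2$, so it is a sum of regular algebraic symplectic cuspidal representations. Each $\pi_v$ lies in the corresponding tempered $L$-packet. We write $V(\pi)$ for the sum of the associated Galois representations.

### 2.3 $(\varphi,\Gamma)$-modules

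Let $\mathcal R$ be the Robba ring for $F_{\mathfrak p}$, let $t\in\mathcal R$ be Fontaine's element, and write $D=D_{\rm rig}$. If $\theta$ is a smooth character, then $\mathcal R(\theta\prod\tau^{n_\tau})$ is de Rham, with weights $n_\tau$ and Weil–Deligne representation $\theta$. The character $\mathrm{cyc}$ corresponds to $|\cdot|\prod\tau$. Write $\mathrm{wt}_\tau(D')$ for the $\tau$-weight of $\det D'$. We use the following facts [Be; KPX, §6.2].

- Saturated submodules of a de Rham module correspond to subrepresentations of its Weil–Deligne representation.
- The modules $\mathcal R(\delta)[1/t]$ are simple. Two of them are isomorphic exactly when the ratio of the characters is *algebraic*, meaning of the form $\prod\tau^{n_\tau}$.
- If $D'\subset D''$ have the same rank, then $\mathrm{wt}_\tau(D')\ge\mathrm{wt}_\tau(D'')$. Equality for all $\tau$ implies $D'=D''$.

## 3. A cusp form

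From now on, assume the hypotheses of Theorem A or Theorem B, and assume $L(\frac12,\Pi)=0$. There are three cases.

- **Case I:** $\varepsilon(\Pi)=+1$.
- **Case II:** $\varepsilon(\Pi)=-1$, in Theorem A.
- **Case III:** $\varepsilon(\Pi)=-1$, in Theorem B.

Fix a non-trivial character $\psi$ of $\mathbb A_F/F$. The theta correspondence matches irreducible genuine representations $\sigma_v$ of $\mathrm{Mp}_{2m}(F_v)$ with pairs $(U_v,\pi_v)$. Here $U_v$ is a quadratic space of dimension $2m+1$ and trivial discriminant, and $\pi_v$ is an irreducible representation of $\mathrm{SO}(U_v)$ [AB, GS].

So the $\sigma_v$ with parameter $\phi_v$ are labelled by characters $\eta_v$ of the component group of $\phi_v$. Let $z_v$ be the image of $-1$ in that group. Then $\eta_v(z_v)$ is the Hasse invariant of $U_v$, normalized to be $1$ on the split space. For finite $v$, we have $z_v\ne1$ exactly when $v$ is relevant.

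### 3.1 The real places

Fix $\tau$ and omit it from the notation. The component group has a basis $c_1,\dots,c_m$ corresponding to the $\lambda_i$. For the discrete series representation labelled by $\eta$, the simple root $e_i-e_{i+1}$ is compact exactly when $\eta(c_ic_{i+1})=-1$. The simple root $e_m$ is compact exactly when $\eta(c_m)=-1$.

Put $\eta^+(c_i)=(-1)^{m-i}$, and let $\eta^-$ differ from $\eta^+$ only at $c_m$. These characters belong to $\mathrm{SO}(2m,1)$ and $\mathrm{SO}(2m-2,3)$ respectively. Let $\sigma^\pm$ be the corresponding discrete series representations of $\mathrm{Mp}_{2m}(\mathbb R)$, and let $U^+$ be the space attached to $\sigma^+$. We have
$$\eta^\pm(z)=\pm e,\qquad e:=(-1)^{m(m-1)/2}.\tag{3.1}$$

Negating all quadratic forms and inverting $\psi$ does not change the Weil representation. So for the local computation we may assume that $U^+$ has signature $(2m,1)$. By [AB], the Harish-Chandra parameter of $\sigma^\pm$ is then $(\lambda_1,\dots,\lambda_{m-1},\pm\lambda_m)$. If $\mathbb H$ is the hyperbolic plane, $U^+\oplus\mathbb H$ has signature $(2m+1,2)$.

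Let $K_\infty=\mathrm{SO}(2)\times\mathrm{SO}(2m+1)$. The antiholomorphic tangent space $\mathfrak n^-$ has highest weight $(-1;1,0,\dots,0)$. Let $\mu=(\mu_0;\mu_1>\dots>\mu_m>0)$ have entries in $\frac12+\mathbb Z$. Let $E_\mu$ be the $K_\infty$-type of highest weight
$$\big(\mu_0+m+\tfrac12;\ (\mu_i-m+i-\tfrac12)_{1\le i\le m}\big).$$
The $\bar\partial$-cohomology in weight $\mu$ of a representation $\pi$ is computed by the complex $\mathrm{Hom}_{K_\infty}(\wedge^\bullet\mathfrak n^-\otimes E_\mu,\pi)$. If $\pi$ is unitary with infinitesimal character $\mu$, all its differentials vanish [Ha, §4]. Put
$$\mu^+=(-\tfrac12;\lambda_1,\dots,\lambda_m),\qquad\mu^-=(\lambda_m;\lambda_1,\dots,\lambda_{m-1},\tfrac12).$$

**Lemma 3.1.** *Let $\omega$ be the Weil representation of $\mathrm{Mp}_{2m}(\mathbb R)\times\mathrm O(2m+1,2)$. The absolutely convergent integral*
$$\int\langle\omega(g)\Phi,\Phi\rangle\,\overline{\langle\sigma^\pm(g)f,f\rangle}\,dg\tag{3.2}$$
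*is non-zero for some $\Phi$ and $f$. In particular the theta lift $\theta(\sigma^\pm)$ is non-zero. It has infinitesimal character $\mu^\pm$, and*
$$\mathrm{Hom}_{K_\infty}(\wedge^{i^\pm}\mathfrak n^-\otimes E_{\mu^\pm},\theta(\sigma^\pm))\ne0,\qquad i^+=m,\quad i^-=m-1.$$

*Proof.* Put $a_i=\lambda_i+i-m+\frac12\ge1$ and $b=\lambda_m+\frac32$. The lowest $\widetilde{\mathrm U}(m)$-type $\Lambda^+$ of $\sigma^+$ has entries $\lambda_i+i$. For $\sigma^-$, the last entry is replaced by $-\lambda_m+m-2$. Subtracting $m-\frac12$ from each entry gives
$$(a_1,\dots,a_m)\ \text{ for }\Lambda^+,\qquad(a_1,\dots,a_{m-1},-b)\ \text{ for }\Lambda^-.$$
So $\Lambda^\pm$ occurs in the joint harmonics. The matching type of $\mathrm O(2)\times\mathrm O(2m+1)$ contains the $K_\infty$-type
$$(0;a_1,\dots,a_m),\qquad\text{respectively}\qquad(b;a_1,\dots,a_{m-1},0).\tag{3.3}$$
Li's theorem [Li, Thm. 4.1] says that (3.2) is non-zero for a discrete series representation of the smaller group whose lowest type occurs in the joint harmonics in this way. The infinitesimal character of the lift is $(\lambda_1,\dots,\lambda_m,\frac12)$ by [Pr], and this is conjugate to $\mu^\pm$.

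A $\widetilde{\mathrm U}(m)$-type $\nu$ has degree $\sum|\nu_i-m+\frac12|$ in the Fock model. The degree is at least
$$\textstyle\sum_{i<m}(\nu_i-m+\frac12)\pm(\nu_m-m+\frac12),$$
with equality for $\nu=\Lambda^\pm$. Every type of $\sigma^\pm$ is $\Lambda^\pm$ plus a sum of positive non-compact roots, and adding such a root does not decrease the displayed quantity. So $\Lambda^\pm$ has minimal degree in $\sigma^\pm$. By [Ho], the type (3.3) occurs in $\theta(\sigma^\pm)$.

Finally, for $i\le m$ the highest weight of $\wedge^i\mathfrak n^-$ is $(-i;1^i,0^{m-i})$. So (3.3) is the sum of the highest weights of $\wedge^{i^\pm}\mathfrak n^-$ and $E_{\mu^\pm}$. It therefore occurs in their tensor product. ∎

### 3.2 A metaplectic form

We use the multiplicity formula of Gan and Ichino [GI]. Let $\Pi=\boxplus\Pi_j$ be a sum of distinct symplectic cuspidal representations. Let $z_{j,v}$ be the class of the element that is $-1$ on the $j$-th summand and $1$ on the others. Then $\sigma=\otimes\sigma_v$ occurs in the discrete spectrum if and only if
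$$\textstyle\prod_v\eta_v(z_{j,v})=\varepsilon(\Pi_j)\quad\text{for all }j.\tag{3.4}$$
Such a $\sigma$ is cuspidal, since it is tempered at infinity.

**Lemma 3.2.** *We may assume that there is a cuspidal $\sigma$ with parameter $\Pi$ such that $\eta_{\mathfrak p}=1$ for all $\mathfrak p\mid p$, and such that $\sigma_\tau=\sigma^+_\tau$ for all $\tau$ in Cases I and III, and $\sigma_\infty=\sigma^-$ in Case II.*

*Proof.* Take these archimedean components, and take $\eta_v=1$ at all finite places. By (3.1), condition (3.4) reads $e=1$ in Theorem A, and $e^d=\varepsilon(\Pi)$ in Theorem B. If it fails and there is a relevant place $v_0\nmid p$, we change $\eta_{v_0}(z_{v_0})$. Under (B2), no place above $p$ is relevant.

The remaining case is $F=\mathbb Q$, $e=-1$ and $\lambda_1-\lambda_2\ge2$. Choose a large prime $v_1\ne p$ at which $\Pi$ is unramified, and a newform of weight $2\lambda_1-1$ on $\Gamma_0(v_1)$. By [Wa, Thm. 4], some quadratic twist $\Pi'$ of it has $L(\frac12,\Pi')\ne0$. By Kato [Ka, Thm. 14.2], the Bloch–Kato Selmer group of $\Pi'$ vanishes. So it suffices to prove $(*)$ for $\Pi\boxplus\Pi'$. This sum is regular, satisfies (A1), and has the same root number as $\Pi$.

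The parameter $\lambda_1-1$ of $\Pi'$ occupies the second of the $m+1$ positions. The product of $\eta^\pm(c_i)$ over the other positions is $\mp e=\pm1$. So (3.4) holds for the summand $\Pi$. We arrange it for $\Pi'$ by choosing $\eta_{v_1}$. ∎

In the last case we rename $\Pi\boxplus\Pi'$ as $\Pi$, and increase $m$ by one. Nothing below requires $\Pi$ to be cuspidal or $V$ to be irreducible.

### 3.3 The theta lift

Let $(U_v,\pi_v)$ correspond to $\sigma_v$. By (3.4), the product of the Hasse invariants of the $U_v$ is $\varepsilon(\Pi)$. We modify this collection as follows.

- In Case I, we change nothing.
- In Case II, we replace $U_\infty$ by $U^+$.
- In Case III, we choose a finite place $\mathfrak l\nmid2p$ at which all data are unramified, and replace $U_{\mathfrak l}$ by the non-split space.

In Cases I and II, references to $\mathfrak l$ are to be ignored. The product of the Hasse invariants is now $1$, so the collection comes from a quadratic space $U$ over $F$.

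Put $G=\mathrm{SO}(U\oplus\mathbb H)$. This group is split above $p$, and it is $\mathrm{SO}(2m+1,2)$ at every real place. So $\mathrm{Res}_{F/\mathbb Q}G$ has a Shimura datum of abelian type and is quasi-split at $p$. The *interior* coherent cohomology is the image of the cohomology of the subcanonical extension of an automorphic bundle in that of its canonical extension.

Put $\mu=(\mu_\tau^+)_\tau$ and $i_0=md$ in Cases I and III. Put $\mu=\mu^-$ and $i_0=m-1$ in Case II.

**Proposition 3.3.** *There is a cuspidal automorphic representation $\Theta$ of $G(\mathbb A_F)$ such that:*

1. *$\Theta_v\hookrightarrow|\cdot|^{-1/2}\rtimes\pi_v$ for every finite $v\ne\mathfrak l$;*
2. *the finite part of $\Theta$ occurs in the interior coherent cohomology of weight $\mu$ and degree $i_0$.*

*Proof.* Consider the theta lifts of $\sigma$ in the Witt tower of $U$. The lifts in dimension at most $2m-1$ vanish. Otherwise almost all Satake parameters of $\sigma$ would contain $q_v^{\pm1/2}$, contrary to temperedness.

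By the Rallis inner product formula [Ya], the lift to $\mathrm O(U)$ can then be non-zero only if $L(\frac12,\sigma)\ne0$. The local factors of tempered representations are finite and non-zero at $\frac12$. So our hypothesis gives $L(\frac12,\sigma)=0$, and this lift vanishes too. By the tower property, the lift to $\mathrm O(U\oplus\mathbb H)$ is cuspidal.

All local lifts to $\mathrm O(U\oplus\mathbb H)$ are non-zero. At a finite $v\ne\mathfrak l$, the representation $\sigma_v$ already lifts to $\mathrm O(U_v)$. At real places we use Lemma 3.1. At $\mathfrak l$, the first occurrence in the split tower is in dimension $2m+1$. The first occurrences in the two towers add up to $4m+4$ [SZ], so the other one is in dimension $2m+3$.

By the inner product formula of [GQT], the squared norm of the global lift is $L(\frac32,\sigma)$ times a product of normalized local zeta integrals. The $L$-value is a convergent Euler product, so it is non-zero. At a finite place, the zeta integral is non-zero because the local lift is [GQT, §11]. At a real place, it is a non-zero multiple of (3.2). So the global lift is non-zero.

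Let $\Theta$ be an irreducible summand of the lift, restricted to $G$. Since $\mathrm O(U\oplus\mathbb H)=G\times\{\pm1\}$, it remains irreducible, and $\Theta_v=\theta(\sigma_v)$. For finite $v\ne\mathfrak l$, this is the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi_v$ [GS, §8; AG, Thm. 4.3]. This proves (1).

Each $\Theta_\tau$ is unitary, so Lemma 3.1 gives non-zero $\bar\partial$-cohomology in weight $\mu$ and degree $i_0$. The $\bar\partial$-cohomology of cusp forms injects into interior cohomology [Ha, §5]. This proves (2). ∎

For each $\mathfrak p\mid p$ we now fix a refinement $\chi_{\mathfrak p}=(\chi_{\mathfrak p,1},\dots,\chi_{\mathfrak p,m+1})$ of $\Theta_{\mathfrak p}$.

- In Theorem A, $\pi_p$ is generic, so it has a refinement by (A1) and Lemma 2.1. By Proposition 3.3(1), we may choose $\chi_p$ with $\chi_{p,1}=|\cdot|^{-1/2}$.
- In Theorem B, the $\alpha_i$ are unitary, so $|\cdot|^{-1/2}\times\alpha_i\cong\alpha_i\times|\cdot|^{-1/2}$. We may therefore choose $\chi_{\mathfrak p}=(\alpha_1,\dots,\alpha_m,|\cdot|^{-1/2})$.

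## 4. A family through $\Theta$

### 4.1 Hecke operators at the bad places

Let $S$ be a finite set of finite places containing $\mathfrak l$, the places above $p$, and all places where any of our data ramify. Let $S'$ be the set of $v\in S$ with $v\nmid p$ and $v\ne\mathfrak l$. We may assume that $S'$ is non-empty.

For $v\in S'$, choose a small compact open subgroup $K_v$ with an Iwahori decomposition relative to $P$. Regard a uniformizer $\varpi_v$ as an element of the factor $\mathrm{GL}_1$ of the Levi subgroup, and put
$$u_v=q_v^{-1/2}\,\delta_P^{1/2}(\varpi_v)\,[K_v\varpi_vK_v].$$
By the Jacquet–Casselman lemma, the non-zero eigenvalues of $u_v$ on $\pi^{K_v}$ are the numbers $\chi(\varpi_v)q_v^{-1/2}$. Here $\chi$ runs over the exponents occurring in the invariants of $r_P(\pi)$ under the Levi part of $K_v$. Such $\chi$ are trivial on $K_v\cap\mathrm{GL}_1$. By Proposition 3.3(1), $u_v$ has the eigenvalue $1$ on $\Theta_v^{K_v}$ once $K_v$ is small.

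Complete the $K_v$ to a neat tame level that is hyperspecial outside $S$ and at which $\Theta$ has fixed vectors. Let $T\subset B$ be the standard maximal torus and Borel subgroup at $p$, so that $T(\mathbb Q_p)=\prod_{\mathfrak p}(F_{\mathfrak p}^\times)^{m+1}$. We use the commutative Hecke algebra generated by the spherical operators outside $S$, the $u_v$, and $T(\mathbb Q_p)$.

### 4.2 Higher Coleman theory

Let $w=(w_\tau)$ run over the Kostant representatives for the Hodge parabolic. At each $\tau$ there is exactly one $w_\tau$ of each length $0,\dots,2m+1$. If $\ell(w_\tau)=i\le m$, then
$$w_\tau^{-1}(\mu_0;\mu_1,\dots,\mu_m)=(\mu_1,\dots,\mu_i,\mu_0,\mu_{i+1},\dots,\mu_m).\tag{4.1}$$
Our $\mu$ is $-w_{0,M}(\kappa+\rho)$ in the notation of [BP].

We use the following results of [BP], which are summarized there in §§1.2–1.4 and proved in §§5–6. They hold for every Shimura datum of abelian type that is quasi-split at $p$. We take the "$+$" theory and omit the nebentypus at $p$ from the notation. All complexes carry the prime-to-$p$ Hecke operators. The subscript $c$ denotes cuspidal cohomology.

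**(BP1)** There are finite slope complexes $C_{w,c}(\mu)\to C_w(\mu)$. The first has cohomology only in degrees $\le\ell(w)$, and the second only in degrees $\ge\ell(w)$. There is a spectral sequence with
$$E_1^{a,b}=\bigoplus_{\ell(w)=a}H^{a+b}(C_w(\mu))$$
converging to finite slope coherent cohomology. There is a compatible one for cuspidal cohomology.

**(BP2)** For a character $\nu$ of $T(\mathbb Z_p)$ with values in an affinoid algebra, there are finite slope complexes $C^{\rm an}_{w,c}(\nu)\to C_w^{\rm an}(\nu)$ with the same vanishing ranges. Locally on the base, their parts of bounded slope are perfect complexes and commute with base change.

**(BP3)** If $\nu$ has algebraic part $\nu_{\rm alg}=w^{-1}\mu-\rho$, there are compatible maps $C_{w,c}(\mu)\to C^{\rm an}_{w,c}(\nu)$ and $C_w(\mu)\to C_w^{\rm an}(\nu)$. A class with refinement $\chi$ maps to a class on which $T(\mathbb Q_p)$ acts by $\chi\delta_B^{-1/2}\nu_{\rm alg}$. The second map is the edge map of a BGG spectral sequence whose terms are cohomology groups of complexes $C_w^{\rm an}(\nu')$. By the vanishing in (BP2), it is injective on $H^{\ell(w)}$.

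**(BP4)** Fix a bound on the slope. If $\nu_{\rm alg}$ is dominant and sufficiently regular, the bounded slope parts of $C_{w,c}^{\rm an}(\nu)$ and $C_w^{\rm an}(\nu)$ compute the corresponding parts of classical cuspidal and usual coherent cohomology.

### 4.3 The family

**Proposition 4.1.** *There exist:*

- *an element $w$ with $\sum_\tau\ell(w_\tau)=i_0$, for which we put $k=w^{-1}\mu$;*
- *a smooth connected affinoid curve $\mathrm{Sp}\,A$, a point $x$ on it, and an infinite set $Z$ of points on it;*
- *a function $s:Z\to\mathbb Z_{>0}$ with finite fibres;*
- *elements $u_v\in A$ for $v\in S'$, and continuous characters $\delta_{\mathfrak p,j}:F_{\mathfrak p}^\times\to A^\times$ for $1\le j\le m+1$;*
- *a continuous representation of $G_{F,S}$ on a projective $A$-module $M$ of rank $2m+2$.*

*These have the following properties.*

1. *We have $M_x^{\rm ss}\cong1\oplus V\oplus\mathrm{cyc}$, $u_v(x)=1$, and*
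$$\delta_{\mathfrak p,j,x}=\chi_{\mathfrak p,j}\,|\cdot|^{1/2}\prod_{\tau}\tau^{\,k_{\tau,j}+1/2},\tag{4.2}$$
*where $\tau$ runs over the embeddings of $F_{\mathfrak p}$.*
2. *For $y\in Z$, we have $M_y\cong V(\pi_y)$ for some $\pi_y$ as in (2.2), with infinitesimal character $k(y)=k+s(y)(m+1,m,\dots,1)$. The number $u_v(y)$ is a non-zero eigenvalue of $u_v$ on $\pi_{y,v}^{K_v}$. Formula (4.2) holds at $y$, with $k(y)$ and a refinement of $\pi_{y,\mathfrak p}$.*
3. *$M_x$ has a quotient $X$ that is a non-split extension*
$$0\to Y\to X\to1\to0,$$
*where $Y$ is $\mathrm{cyc}$ or an irreducible summand of $V$.*

*Proof.* **Step 1: an interior analytic class.** Localize at the system of eigenvalues given by $\Theta$, by $u_v=1$, and by the $\chi_{\mathfrak p}$. By Proposition 3.3, the map from cuspidal to usual cohomology is non-zero in degree $i_0$.

By (BP1), the source has graded pieces only for $a\ge i_0$, and the target only for $a\le i_0$. The map respects the decreasing filtrations, so it factors through the graded pieces with $a=i_0$. Hence
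$$H^{i_0}(C_{w,c}(\mu))\to H^{i_0}(C_w(\mu))$$
is non-zero for some $w$ of length $i_0$. By (BP3), the map $H^{i_0}(C^{\rm an}_{w,c}(\nu))\to H^{i_0}(C^{\rm an}_w(\nu))$ is non-zero at the corresponding system of eigenvalues $\mathfrak m$.

**Step 2: deformation.** Let $\nu_1$ be the algebraic weight $(m+1,\dots,1)$ at every $\tau$. The characters $\nu\nu_1^s$, for sufficiently divisible integers $s$, interpolate over a small disc $\mathrm{Sp}\,A_0$ around $s=0$. Let $C_c\to C$ be bounded slope parts of the analytic complexes over $A_0$, chosen to contain $\mathfrak m$. Put
$$H=\mathrm{im}\big(H^{i_0}(C_c)\to H^{i_0}(C)\big).$$

By (BP2), $C$ is represented by finite projective modules in degrees $\ge i_0$. So $H^{i_0}(C)$ and $H$ are torsion-free. Likewise $C_c$ is represented in degrees $\le i_0$, so $H^{i_0}(C_c)$ surjects onto $H^{i_0}$ of the fibre at $s=0$.

Lift the class of Step 1 to $H^{i_0}(C_c)_{\mathfrak m}$. Its image in $H^{i_0}(C)_{\mathfrak m}$ has non-zero specialization, so $H_{\mathfrak m}\ne0$. The Hecke algebra acting faithfully on $H$ is therefore finite flat over $A_0$, and it has a point $x$ corresponding to $\mathfrak m$.

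Let $\mathrm{Sp}\,A$ be the normalization of a reduced irreducible component through $x$, and lift $x$ to it. This curve is finite and surjective over the disc. Let $(\xi_{\mathfrak p,j})$ be the resulting character of $T(\mathbb Q_p)$, and put $\delta_{\mathfrak p,j}=\xi_{\mathfrak p,j}\,\mathrm{cyc}^{m+2-j}$. Since $\rho_j=m+\frac32-j$, (BP3) gives (4.2).

**Step 3: classical points.** The formation of $H$ commutes with specialization at all but finitely many points of the disc. Let $Z$ be the set of points over the large, sufficiently divisible, positive integers $s$. By (BP4), every $y\in Z$ occurs in classical interior cohomology.

Interior classes are represented by square-integrable automorphic forms [Ha, §5]. So $y$ comes from a representation $\pi_y$ in the discrete spectrum, and (2.2) applies to it. We remove from $Z$ the finitely many zeros of the $u_v$.

**Step 4: Galois representations.** The spherical operators preserve the integral structures, so their eigenvalues are power-bounded. After shrinking the disc, the traces of the $V(\pi_y)$ interpolate to a continuous pseudocharacter $G_{F,S}\to A$ [Ch, Prop. 7.1.1]. By Proposition 3.3(1), its value at $x$ is the trace of $1\oplus V\oplus\mathrm{cyc}$.

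After replacing the curve by a finite normal cover, this pseudocharacter is the trace of a representation $M=\bigoplus M_i$, with each $M_i$ projective over $A$ and generically absolutely irreducible [BC, Lemma 7.8.11]. Almost all fibres of each $M_i$ are irreducible. So after removing finitely many points from $Z$, we have (1) and (2).

**Step 5: the lattice.** The trivial character occurs exactly once in $M_x^{\rm ss}$, say in the fibre of $M_1$. Then $M_1$ has rank greater than one. Otherwise its fibre at $y\in Z$ would be a de Rham character of $G_F$ that is pure of weight $-1$. Since $F$ is totally real, every de Rham character is a finite order twist of a power of $\mathrm{cyc}$, so it has even weight.

Let $\mathcal O$ be the completed local ring at $x$, and let $R$ be the image of $\mathcal O[G_F]$ in $\mathrm{End}(M_1\otimes\mathcal O)$. Lift the idempotent of $R/\mathrm{rad}\,R$ attached to the trivial character to an idempotent $e_1\in R$. Choose a non-zero vector $m_1\in e_1(M_1\otimes\mathcal O)$.

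By irreducibility, $Rm_1$ is a lattice. It is a quotient of $Re_1$, so its only simple quotient is the trivial character. Modify $M_1$ at the point $x$ alone so that its completion is $Rm_1$. This preserves (1) and (2). Any quotient $X$ of $M_{1,x}$ of length two now satisfies (3). ∎

## 5. Local properties at $x$

**Lemma 5.1.** *Let $v\in S'$, and let $g\in W_{F_v}$ correspond to $\varpi_v$. There are an open subgroup $I'$ of inertia and a non-zero vector of $M_x$ fixed by both $I'$ and $g$.*

*Proof.* Let $I'$ be the preimage of $K_v\cap\mathrm{GL}_1$ under local reciprocity. Let $y\in Z$. Then $u_v(y)=\chi(\varpi_v)q_v^{-1/2}$, for an exponent $\chi$ of $\pi_{y,v}$ that is trivial on $K_v\cap\mathrm{GL}_1$.

By Lemma 2.1(1), the character $\chi|\cdot|^{1/2}$ occurs in $\ker N\subset\mathrm{WD}(M_y)$. On $\ker N$, the Galois action and the Weil–Deligne action of the Weil group agree. So $M_y$ has a non-zero $I'$-fixed vector on which $g$ acts by $u_v(y)$.

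At any point of the curve, the space of such vectors is dual to the fibre of one finite $A$-module. This module is the quotient of $M^\vee$ by the images of the transposes of $g-u_v$ and of $\gamma-1$ for $\gamma\in I'$. Its support contains the infinite set $Z$, so it contains $x$. Finally, $u_v(x)=1$. ∎

Now fix $\mathfrak p\mid p$ and omit it from the notation. Put $\delta_{2m+3-j}=\mathrm{cyc}\cdot\delta_j^{-1}$ and $\Delta_j=\delta_1\cdots\delta_j$.

**Lemma 5.2.** *There is a flag of saturated submodules $0=D_0\subset D_1\subset\dots\subset D_{2m+2}=D(M_x)$ such that*
$$(D_j/D_{j-1})[1/t]\cong\mathcal R(\delta_{j,x})[1/t].$$
*For $j\le m+1$ it satisfies*
$$\mathrm{wt}_\tau(D_j)\le\sum_{i\le j}(k_{\tau,i}+\tfrac12).\tag{5.1}$$

*Proof.* Let $\varpi$ be a uniformizer. Each $\delta_j(\varpi)$ is a unit of $A$, so its valuation is bounded on the curve.

Let $y\in Z$ with $s(y)$ large. The weights of $\delta_{1,y},\dots,\delta_{2m+2,y}$ are the Hodge–Tate weights of $M_y$ in decreasing order, and the gaps between them tend to infinity with $s(y)$. So the smooth parts of the $\delta_{j,y}$ have widely separated valuations at $\varpi$. By Lemma 2.1(2), $\mathrm{WD}(M_y)$ is the direct sum of these smooth parts, and $N=0$.

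Their ordering gives a triangulation of $D(M_y)$. The determinant of its $j$-th step is $\mathcal R(\Delta_{j,y}\prod\tau^{-n_\tau})$, where each $n_\tau$ is either zero or at least the smallest gap. A submodule of an étale module has non-negative slope. Hence
$$\textstyle\mathrm{val}(\Delta_{j,y}(\varpi))\ge\mathrm{val}(\varpi)\sum_\tau n_\tau .$$
The left side is bounded, so all $n_\tau$ vanish for large $s(y)$. Thus $D(M_y)$ is trianguline with parameters $\delta_{j,y}$.

For a set $I\ne\{1,\dots,j\}$ of $j$ indices, put $\delta_I=\prod_{i\in I}\delta_i$. The character $\delta_{I,y}/\Delta_{j,y}$ has bounded valuation at $\varpi$, while all its weights tend to $-\infty$. So for large $s(y)$ it is not algebraic, and
$$H^0\big(\mathcal R(\delta_{I,y}/\Delta_{j,y})[1/t]\big)=0.\tag{5.2}$$
In particular these triangulations are strict in the sense of [KPX].

Apply [KPX, Cor. 6.3.10]. The proper birational modification in that result is trivial, because our curve is smooth. We obtain a filtration $\mathcal F_\bullet$ of $D(M)[1/t]$ whose graded pieces are the $\mathcal R_A(\delta_j)[1/t]$, up to twists by invertible $A$-modules. Put $D_j=D(M_x)\cap\mathcal F_{j,x}$. This proves the first assertion.

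The cohomology of $\wedge^jD(M)(\Delta_j^{-1})$ is computed by a perfect complex compatible with base change [KPX, §4.4]. Its fibres at almost all $y\in Z$ have non-zero $H^0$. So $H^0(\wedge^jD(M)(\Delta_j^{-1}))$ is a non-zero finite torsion-free $A$-module. Choose an element $f$ of it that is not divisible by the maximal ideal of $x$. Then $f_x\ne0$.

By (5.2) and the Zariski density of $Z$, every graded piece of $\wedge^jD(M)(\Delta_j^{-1})[1/t]$ with $I\ne\{1,\dots,j\}$ has zero $H^0$. Hence $f$ lies in $(\det\mathcal F_j)(\Delta_j^{-1})$. So $f_x$ is an embedding $\mathcal R(\Delta_{j,x})\hookrightarrow\det D_j$. Comparing weights gives (5.1). ∎

## 6. Proofs of the theorems

Let $0\ne[X]\in H^1(G_{F,S},Y)$ be the class from Proposition 4.1(3). The kernel of $M_x\to X$ has constituents among those of $V\oplus\mathrm{cyc}$. This gives the following principle.

**(6.1)** *Let $\mathfrak F$ be a left exact functor on local Galois representations, with $\mathfrak F(V)=\mathfrak F(\mathrm{cyc})=0$. If $\mathfrak F(M_x)\ne0$, then $\mathfrak F(X)\to\mathfrak F(1)$ is non-zero.*

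Indeed, both maps $\mathfrak F(M_x)\to\mathfrak F(X)\to\mathfrak F(1)$ are injective.

For $v\in S'$, apply (6.1) to the functor of invariants under $I'$ and $g$. It vanishes on $V$ by the bound on Frobenius eigenvalues in §2.1, and on $\mathrm{cyc}$ because $\mathrm{cyc}(g)=q_v^{-1}$. By Lemma 5.1, $X$ splits over $I'$. Since $I'$ has finite index in inertia and the coefficients have characteristic zero, we obtain:

**(6.2)** *The class $[X]$ is unramified at every finite $v\nmid p$ other than $\mathfrak l$.*

### Proof of Theorem A

Here there is no place $\mathfrak l$. Since $\chi_{p,1}=|\cdot|^{-1/2}$, formula (4.2) shows that $\delta_{1,x}$ is algebraic. By Lemma 5.2,
$$D_{\rm cris}(M_x)^{\varphi=1}=H^0(D(M_x)[1/t])\ne0.$$
The functor $D_{\rm cris}(-)^{\varphi=1}$ vanishes on $\mathrm{cyc}$, and on $V$ by (2.1). By (6.1), the map $D_{\rm cris}(X)\to D_{\rm cris}(1)$ is surjective. This says that $[X]$ lies in $H^1_f(\mathbb Q_p,Y)$.

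Together with (6.2), this gives $0\ne[X]\in H^1_f(\mathbb Q,Y)$. By Kummer theory, $H^1_f(\mathbb Q,L(1))=\mathbb Z^\times\otimes L=0$. So $Y$ is a summand of $V$, and $H^1_f(\mathbb Q,V)\ne0$. ∎

### Proof of Theorem B

Now the units of $F$ may give crystalline extensions of $1$ by $\mathrm{cyc}$, so we need finer information at $p$. Put $h_\tau=\sum_{i=1}^m(\lambda_{\tau,i}+\frac12)$. Fix $\mathfrak p\mid p$, and let $\mathcal A$ be one of the two sets
$$\mathcal A_m=\{\alpha_i|\cdot|^{1/2}:1\le i\le m\},\qquad\mathcal A_{m+1}=\mathcal A_m\cup\{1\}.$$

**Step 1: a lower bound for weights.** The smooth parts of the $\delta_{j,x}$ are, in order,
$$\alpha_1|\cdot|^{1/2},\dots,\alpha_m|\cdot|^{1/2},\ 1,\ |\cdot|,\ \alpha_m^{-1}|\cdot|^{1/2},\dots,\alpha_1^{-1}|\cdot|^{1/2}.$$
Let $j=m$ or $m+1$, and $\mathcal A=\mathcal A_j$. The simple factors of $D_j[1/t]$ are of the form $\mathcal R(\theta)[1/t]$ with $\theta\in\mathcal A$. By (B2) and the unitarity of the $\alpha_i$, no simple factor of $D(M_x)[1/t]/D_j[1/t]$ has this form.

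It follows that for every subquotient $Q$ of $M_x$, the module $D(Q)[1/t]$ has a unique submodule accounting for exactly its simple factors of this form. The formation of this submodule is exact in $Q$. Let $D^{\mathcal A}(Q)$ be its intersection with $D(Q)$. Then $D^{\mathcal A_j}(M_x)=D_j$.

For an exact sequence $0\to Q'\to Q\to Q''\to0$, the sequence
$$0\to D^{\mathcal A}(Q')\to D^{\mathcal A}(Q)\to D^{\mathcal A}(Q'')\tag{6.3}$$
is exact, and its last map is surjective after inverting $t$. By §2.3,
$$\mathrm{wt}_\tau D^{\mathcal A}(Q)\ge\mathrm{wt}_\tau D^{\mathcal A}(Q')+\mathrm{wt}_\tau D^{\mathcal A}(Q'').\tag{6.4}$$
If equality holds for all $\tau$, the last map of (6.3) is surjective.

By (B2), $D^{\mathcal A}(V)$ carries the $m$ positive weights of $V$, so $\mathrm{wt}_\tau D^{\mathcal A}(V)=h_\tau$. Also $D^{\mathcal A}(\mathrm{cyc})=0$, and $D^{\mathcal A}(1)$ is $0$ or $\mathcal R$. Applying (6.4) along a composition series of $M_x$ gives
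$$\mathrm{wt}_\tau(D_m)\ge h_\tau,\qquad\mathrm{wt}_\tau(D_{m+1})\ge h_\tau.\tag{6.5}$$

**Step 2: determining $w$.** Recall that $\mu_\tau=(-\frac12;\lambda_{\tau,1},\dots,\lambda_{\tau,m})$. Suppose that $\ell(w_\tau)<m$ for some $\tau$, and take $\mathfrak p$ to be the place that $\tau$ induces. By (4.1), the first $m$ entries of $k_\tau$ are $\lambda_{\tau,1},\dots,\lambda_{\tau,m-1}$ and $-\frac12$, in some order. Then (5.1) gives $\mathrm{wt}_\tau(D_m)<h_\tau$, which contradicts (6.5).

So $\ell(w_\tau)\ge m$ for all $d$ embeddings $\tau$. Since $\sum_\tau\ell(w_\tau)=md$, every $w_\tau$ has length $m$. Therefore
$$k_\tau=(\lambda_{\tau,1},\dots,\lambda_{\tau,m},-\tfrac12).$$

**Step 3: the extension at $\mathfrak p$.** Take $\mathcal A=\mathcal A_{m+1}$. Now (5.1) gives $\mathrm{wt}_\tau(D_{m+1})\le h_\tau$, so the second inequality of (6.5) is an equality. Apply (6.4) first to $M_x\to X$, then to $X\to1$, and then along a composition series of $\ker(M_x\to X)$. Each of these inequalities must be an equality. In particular,
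$$0\to D^{\mathcal A}(Y)\to D^{\mathcal A}(X)\to\mathcal R\to0\tag{6.6}$$
is exact.

**Step 4: $Y$ is not $\mathrm{cyc}$.** Suppose that it is. Then $D^{\mathcal A}(Y)=0$, and (6.6) shows that $X$ splits at every $\mathfrak p\mid p$. By (6.2) and Kummer theory, $[X]$ is an element $\beta\in\mathcal O_F[1/\mathfrak l]^\times\otimes L$ that is locally trivial at all places above $p$.

In Case III, taking the norm to $\mathbb Q$ gives $\mathrm{ord}_{\mathfrak l}(\beta)\log_p(\mathrm N\mathfrak l)=0$, so $\mathrm{ord}_{\mathfrak l}(\beta)=0$. Thus in every case $\beta\in\mathcal O_F^\times\otimes L$. Leopoldt's conjecture now gives $\beta=0$, a contradiction.

**Step 5: conclusion.** So $Y$ is a summand of $V$. By (B2), $D^{\mathcal A}(Y)$ is de Rham with positive weights. Hence $H^1(\Gamma,D^+_{\rm dif}(D^{\mathcal A}(Y)))=0$, and the extension (6.6) is de Rham. Thus $[X]\in H^1_g(F_{\mathfrak p},Y)$ for every $\mathfrak p\mid p$.

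By (2.1), this group equals $H^1_f(F_{\mathfrak p},Y)$, and there is no condition to check at places prime to $p$. Therefore
$$0\ne[X]\in H^1_f(F,Y)\subset H^1_f(F,V).\qquad∎$$

## 7. Proofs of the corollaries

*Proof of Corollary C.* By [NT], $\Pi=\mathrm{Sym}^n\pi_f$ is a cuspidal representation of $\mathrm{GL}_{n+1}$. It is regular algebraic and symplectic, with $m=(n+1)/2$. Condition (A1) holds because $f$ is not supercuspidal at $p$. It remains to check (A2).

- If $n\equiv\pm1\pmod8$, then $m\equiv0,1\pmod4$.
- If $n\ge3$ and $k\ge4$, then $\lambda_1-\lambda_2=k-1\ge2$.
- At a prime dividing $N$ exactly once, $\Pi$ is a twist of the Steinberg representation, so that prime is relevant.

These cover all cases, and Theorem A applies. ∎

*Proof of Corollary D.* Let $\Pi$ correspond to $E'$. Finiteness of the Selmer group gives $H^1_f(F,V)=0$. It also gives $\varepsilon(\Pi)=+1$, by the $p$-parity theorem over totally real fields, which is due to Dokchitser–Dokchitser and Nekovář and was completed in [GM]. So (B3) holds, and (B1) holds by [Br].

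Condition (B2) is unchanged by quadratic twists, so we check it for $E$. At an ordinary place, the two Frobenius eigenvalues have different valuations, and the ordinary line has weight $1$ at every embedding.

At a supersingular place, let $e_{\mathfrak p}$ and $f_{\mathfrak p}$ be the ramification index and the residue degree. Both are odd. The eigenvalues of $\varphi^{f_{\mathfrak p}}$ on the two-dimensional $F_{\mathfrak p}$-space $D_{\rm dR}(V_pE)$ have valuation $-f_{\mathfrak p}/2\notin e_{\mathfrak p}^{-1}\mathbb Z$. So they do not lie in $F_{\mathfrak p}$, and they are distinct. The line $\mathrm{Fil}^0$ is defined over $F_{\mathfrak p}$, so it is not an eigenline under any embedding. Either eigenline therefore has weight $1$ at every embedding.

Thus (B2) holds, and Theorem B gives $L(E'/F,1)\ne0$. ∎
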